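# A Singular Minimizer of the Thin One-Phase Problem with Quadric Free Boundary in Dimension Seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a singular energy minimizer of the thin one-phase problem in dimension seven, the lowest dimension in which one is conjectured to exist. It is homogeneous of degree $1/2$, and its free boundary is an $O(3)\times O(4)$-invariant quadric cone. By separation of variables in confocal coordinates, we embed the cone in a monotone family of functions whose free boundaries are hyperboloids. We then correct the vector field associated with this family to obtain a calibration.

## 1 Introduction

The thin one-phase problem is the analogue, for the half-Laplacian, of the Bernoulli problem of Alt and Caffarelli [AC81]. The regularity of its free boundaries is governed by the first dimension $k^*$ in which a non-flat minimizing cone exists. Three lines of work are relevant here.

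**Regularity theory.** Caffarelli, Roquejoffre and Sire [CRS10] introduced the problem for $(-\Delta)^s$, $0<s<1$. The thin problem is the case $s=1/2$. By [DR12, DS15, EKPSS21], the free boundary of a minimizer over $\mathbb R^n$ is regular off a set of dimension at most $n-k^*$, and $k^*\ge3$. To our knowledge, the literature contains no singular minimizer in any dimension. The authors of [EKPSS21] conjectured that $k^*\le 8$ for $s\ge1/2$. Fernández-Real and Ros-Oton [FR24] showed that axially symmetric stable cones are flat for $n\le5$, and conjectured that all stable cones are flat for $n\le6$.

**Singular cones in related problems.** For the classical Bernoulli problem, De Silva and Jerison [DJ09] found a singular minimizer in $\mathbb R^7$. Firester, Tsiamis and Wang [FTW26] found further examples with bi-orthogonal symmetry, and [Ope26] shows that seven is the critical dimension. For the fractional perimeter, del Pino and Wei [dPW26] proved that the Simons cone in $\mathbb R^8$ is minimizing.

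**Harmonic functions with quadric branching sets.** Near its free boundary, a solution of the thin problem behaves like $\operatorname{Re}\sqrt z$, as a $\mathbb Z_2$ harmonic function does. Yan [Yan25] and Zhou [Zho26] constructed such functions by separating variables in confocal coordinates whose focal quadric is the branching set. In particular, [Zho26] treats the hyperbola. They arrange that the coefficient of $\sqrt z$ vanishes. We borrow their method and make that coefficient constant instead.

Write $X=(x,y)\in\mathbb R^n\times(0,\infty)$. For a ball $\mathcal B$ centered on $\{y=0\}$, put
$$J(v,\mathcal B)=\int_{\mathcal B\cap\{y>0\}}|\nabla v|^2+\frac\pi2\,\big|\{x:(x,0)\in\mathcal B,\ v(x,0)>0\}\big| .$$
Multiplying $v$ by a constant replaces $\pi/2$ by any other positive number.

**Definition 1.1.** A function $U\ge0$, of class $H^1$ on bounded sets, is a *global minimizer* if $J(U,\mathcal B)\le J(v,\mathcal B)$ for every $\mathcal B$ and every $v$ of the same class that equals $U$ outside $\mathcal B$.

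Our main result is the following.

**Theorem 1.2.** *There are $\alpha\in(1.04,1.07)$ and a global minimizer $U$ on $\mathbb R^7\times(0,\infty)$, homogeneous of degree $1/2$ and invariant under $O(3)\times O(4)$, such that*
$$\{U(\cdot,0)>0\}=\{(x',x'')\in\mathbb R^3\times\mathbb R^4:\ |x'|<\alpha|x''|\}.$$

By Fubini's theorem, $U$ remains a minimizer when dummy variables are added. This gives:

**Corollary 1.3.** *We have $k^*\le7$. For each $n\ge7$ there is a global minimizer over $\mathbb R^n$ whose free boundary is singular exactly along an $(n-7)$-plane.*

This proves the conjecture of [EKPSS21] for the thin problem, with a better bound. The bound is optimal if the conjecture of [FR24] holds. We do not address that conjecture, or the orders $s\neq1/2$.

In Section 2 we construct $U$ and an increasing family $W_\varepsilon$ with $W_0=U$. The members with $\varepsilon\ne0$ are not barriers, because their free boundary coefficient errs in the unfavorable direction. In Section 3 we absorb this error with a second vector field, which encodes a Hardy inequality. The general scheme is that of calibrations [ABD03] and subcalibrations [DP09]. Every numerical step is an explicit elementary inequality, with decimals rounded in the safe direction.

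## 2 Quadric Free Boundaries

In this section we construct the family $W_\varepsilon$. In formulas with an index $j$, upper signs refer to $j=1$ and lower signs to $j=2$.

### 2.1 Confocal coordinates

For $\alpha\in[1.04,1.07]$ set
$$\beta=1/\alpha,\quad L=\alpha+\beta,\quad d=\alpha-\beta,\quad \delta=2\alpha-\beta,\quad D=4\alpha-3\beta,$$
and $\ell_1=\alpha$, $\ell_2=\beta$, $s_j=\pm\frac12$. Note that $0.0784\le d\le0.1355$. For $0<\xi_j<\ell_j$ and $-\beta<t<\alpha$, define
$$\kappa_j=(1-\xi_j/\ell_j)(1+\ell_j\xi_j)=1\pm d\xi_j-\xi_j^2,\qquad \Pi=(1+\alpha t)(1-\beta t),$$
$$\mu_1=(1-\beta\xi_1)^{1/2}(1+\alpha\xi_1),\quad \mu_2=(1+\beta\xi_2)^{1/2}(1-\alpha\xi_2),\quad M=(1+\alpha t)^{1/2}(1-\beta t),$$
$$a_j=1\pm t\xi_j,\qquad \sigma=\xi_1+\xi_2,\qquad \theta_j=\xi_j/\sigma .$$
Then $\kappa_j\mu_j'/\mu_j=(\pm\delta-3\xi_j)/2$. The quotients $\kappa_j/a_j$, $\Pi/a_j$ and $\Pi/(a_1a_2)$ are bounded.

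Let $\Omega=\{y>0,\ x'\ne0,\ x''\ne0\}$. We parametrize $(X,\varepsilon)\in\Omega\times\mathbb R$, modulo $O(3)\times O(4)$, by $R>0$ and $\xi_1,\xi_2,t$:
$$\begin{aligned}|x'|^2&=R^2\frac{(\alpha-\xi_1)(\alpha+\xi_2)(1+\alpha t)}{\alpha L}, & y^2&=R^2\xi_1\xi_2,\\ |x''|^2&=R^2\frac{(\beta+\xi_1)(\beta-\xi_2)(1-\beta t)}{\beta L}, & \varepsilon&=tR^2 .\end{aligned}\tag{2.1}$$

**Lemma 2.1.** *These are smooth coordinates. For fixed $\varepsilon$, the Euclidean metric in the variables $(|x'|,|x''|,y)$ is*
$$\frac{a_1a_2}{\Pi}\,dR^2+\sum_j\frac{R^2\sigma a_j}{4\xi_j\kappa_j}\,d\xi_j^2 .\tag{2.2}$$
*Moreover,*
$$|X|^2=R^2+\varepsilon(d-\xi_1+\xi_2),\tag{2.3}$$
$$dX\,d\varepsilon=\mathrm{const}\cdot R^9Ma_1a_2\,\sigma(\xi_1\xi_2)^{-1/2}\mu_1\mu_2\,dR\,d\xi_1\,d\xi_2\,dt,\tag{2.4}$$
*and, at fixed $X$,*
$$\partial_\varepsilon\xi_j=\pm\frac{\theta_j\kappa_j}{R^2a_j},\qquad \partial_\varepsilon t=\frac{\Pi}{R^2a_1a_2}.\tag{2.5}$$

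*Proof.* There is exactly one $R^2>\max(-\alpha\varepsilon,\beta\varepsilon)$ for which the three numbers
$$p_1=\frac{|x'|^2}{R^2+\alpha\varepsilon},\qquad p_2=\frac{y^2}{R^2},\qquad p_3=\frac{|x''|^2}{R^2-\beta\varepsilon}$$
sum to one. Then $-\xi_1$ and $\xi_2$ are the two simple roots of $\frac{p_1}{\lambda+\alpha}+\frac{p_2}\lambda+\frac{p_3}{\lambda-\beta}=0$. Formula (2.3) is the sum of the first three expressions in (2.1). Differentiating (2.1) and comparing partial fractions gives (2.2), and hence (2.4). Finally, $\xi_j$ and $t$ are annihilated by $X\cdot\nabla+2\varepsilon\partial_\varepsilon$, where $2X=\nabla|X|^2$. So (2.5) follows from (2.2) and (2.3). ∎

### 2.2 The separated equations

On $[0,\ell_j]$ consider
$$\big(\xi^{1+s_j}\kappa_j\mu_jE'\big)'=\frac{s_j}4\Big[(7+s_j)\xi-\Big(B\pm D+\frac d2\Big)\Big]\xi^{s_j}\mu_jE .\tag{2.6}$$
This is a Sturm–Liouville problem with eigenvalue parameter $B$. Its natural boundary conditions select the Frobenius exponent $0$ at both ends. Let $B_j(\alpha)$ be the value of $B$ for the ground state $E_j$, normalized by $E_j(0)=1$. Then $E_j$ is positive and smooth on the closed interval, and $B_j$ is continuous in $\alpha$.

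Put
$$K_j=\kappa_j\Big(1+\frac{2\xi E_j'}{s_jE_j}\Big).$$
Equation (2.6) becomes the Riccati equation
$$-2\kappa_jK_j'=B_j\kappa_j-s_j\frac{\kappa_j-K_j^2}{\xi}-(3\xi\mp\delta)K_j .\tag{2.7}$$

We estimate $B_j$ and $K_j$ by Barta's method [Bar37]. Let $0<c\le0.7$ and $\zeta=\xi/(c+\xi)$. The function $E_{j,c}=(c+\xi)^{-s_j/2}$ satisfies (2.6) with $B$ replaced by
$$B_{j,c}(\xi)=A_0(1-\zeta)^2+A_1\zeta(1-\zeta)+5c\zeta^2,$$
$$A_0=\frac{2(1+s_j)}c\mp D-\frac d2,\qquad A_1=(7+s_j)c+\frac{s_j}c\mp\delta .$$
The coefficient of $\zeta^2$ is $(2+s_j)(1/c-c\mp d)>0$. The values at the right endpoint are
$$B_{1,c}(\alpha)=\frac{3L}{1+\alpha/c}+\frac\beta2,\qquad B_{2,c}(\beta)=\frac{4L}{1+\beta/c}-\frac\alpha2 .$$

**Lemma 2.2.** *We have $\min B_{j,c}\le B_j\le\max\{B_{j,c}(0),B_{j,c}(\ell_j)\}$ and $K_j\le\kappa_j$. If $B_{j,c}(\ell_j)<B_j$, then $K_j\ge c\kappa_j/(c+\xi)$.*

*Proof.* The Wronskian identity reads
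$$\Big[\xi^{s_j}\mu_jE_jE_{j,c}\Big(K_j-\frac{c\kappa_j}{c+\xi}\Big)\Big]'=\frac12(B_{j,c}-B_j)\,\xi^{s_j}\mu_jE_jE_{j,c}.$$
The bracket vanishes at both ends. So $B_{j,c}-B_j$ has weighted mean zero, and convexity in $\zeta$ gives the bounds on $B_j$. If $B_{j,c}(\ell_j)<B_j$, this difference is first positive and then negative, so the bracket is nonnegative. Similarly, the bracket in (2.6) is first negative and then positive. Hence $E_j'/s_j\le0$, which means $K_j\le\kappa_j$. ∎

**Proposition 2.3.** *There is $\alpha\in(1.04,1.07)$ with $B_1(\alpha)=B_2(\alpha)=:B$. For this $\alpha$ we have $2.65\le B\le2.81$. With $b=9/16$,*
$$\frac{b\,\kappa_j}{b+\xi}\le K_j\le\kappa_j .\tag{2.8}$$

*Proof.* The number $B_1+D+d/2$ is the minimum of
$$\frac{\int\big(8\xi\kappa_1E'^2+\frac{15}2\xi E^2\big)\xi^{1/2}\mu_1}{\int E^2\xi^{1/2}\mu_1}.$$
Take $E=1-u/5$ with $u=\xi/\alpha$. The normalized moments of $\sqrt{u(1-u)}$ are $1,\frac12,\frac5{16},\frac7{32},\frac{21}{128}$, so the quotient equals
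$$\alpha\,\frac{0.06\,\alpha^{-2}+2.938125+1.75421875\,\alpha^2}{0.8125+0.38375\,\alpha^2}\le4\alpha .$$
Therefore $B_1\le(7\beta-\alpha)/2$. In particular, $B_1(1.07)<2.74$, and $B_1<2.81$ for $\alpha\ge1.05$.

For lower bounds take $c=0.7$. The minimum of the quadratic over all real $\zeta$ is $(14A_0-A_1^2)/(4(A_0+3.5-A_1))$, which gives:

| $j$ | $\alpha$ | $A_0\ge$ | $A_1\ge$ | $B_j>$ |
|---|---|---|---|---|
| 1 | 1.04 | 2.971 | 4.845 | 2.78 |
| 1 | 1.07 | 2.741 | 4.758 | 2.65 |
| 2 | 1.07 | 2.837 | 5.041 | 2.75 |

For $j=1$, both $A_0$ and $A_1$ decrease in $\alpha$, so $B_1>2.65$ on the whole range.

Now take $j=2$ and $c=2/3$. At $\alpha=1.04$ the two end values are below $2.74$ and $2.76$. For $\alpha\le1.05$ they are below $2.80$ and $2.78$.

Thus $B_1-B_2$ is positive at $1.04$ and negative at $1.07$, and $2.65\le B\le2.81$ at any zero. For $c=b$, both right endpoint values are below $2.6$. Lemma 2.2 then gives (2.8). ∎

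### 2.3 Construction

Fix this $\alpha$, and define
$$W_\varepsilon(X)=\sqrt{R\xi_1}\,E_1(\xi_1)E_2(\xi_2)\,e^{bt/4},\qquad U=W_0 .$$
The function $U$ is homogeneous of degree $1/2$. We write $\dot W=\partial_\varepsilon W$.

**Proposition 2.4.** *In $\Omega$ we have $\Delta U=0$, $\varepsilon\Delta W_\varepsilon\le0$, $|\nabla W|^2\le C/(R\sigma)$, and*
$$\dot W=\frac{W}{4\sigma R^2}\sum_j\frac{K_j+b\Pi\xi_j}{a_j}>0 .\tag{2.9}$$
*The trace of $W_\varepsilon$ is positive exactly where $|x'|^2/\alpha-|x''|^2/\beta<\varepsilon$.*

*Proof.* Write $W=\sqrt y\,(\xi_1/\xi_2)^{1/4}E_1E_2e^{bt/4}$. Then (2.9) follows from (2.5) and the identity $\sigma=\xi_1a_2+\xi_2a_1$. The gradient bound follows from (2.2). On $\{y=0\}$ we have $\xi_1\xi_2=0$ and $|x'|^2/\alpha-|x''|^2/\beta=\varepsilon-R^2(\xi_1-\xi_2)$, which identifies the positivity set.

Let $\mathsf D=R\partial_R$ at fixed $\varepsilon$, and let $\mathcal A_j=\xi_j^{1/2}\mu_j^{-1}\partial_j\big(\xi_j^{1/2}\kappa_j\mu_j\partial_j\big)$. By Lemma 2.1,
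$$a_1a_2R^2\Delta=\frac4\sigma(a_2\mathcal A_1+a_1\mathcal A_2)+\Pi\mathsf D^2+(7+Dt-\Pi)\mathsf D .$$
Put $T=B-D+d/2$. By (2.6), $\mathcal A_j$ multiplies the $\xi_j$-factor of $W$ by $-\frac18(\frac{13}2\xi_j\pm T)$. So the first term contributes $-\frac{13}4+\frac{Tt}2$ to $a_1a_2R^2\Delta W/W$. Since $\mathsf Dt=-2t$, we obtain
$$a_1a_2R^2\frac{\Delta W}W=\frac t2\Big[B-5b+\Big(\frac{1+b^2}2-b\delta\Big)t-\Big(2b-\frac{b^2}2(d-t)\Big)t^2\Big].$$
The bracket is at most $-0.0025+0.03|t|-0.95t^2<0$. ∎

By (2.4) and the gradient bound, $U$ is of class $H^1$ on bounded sets. It remains to show that $U$ minimizes.

## 3 Minimality

In this section we prove Theorem 1.2. To treat both signs of $t$ together, set
$$(r,w)=(\beta t,\alpha t)\ \text{ for }t\ge0,\qquad (r,w)=(\alpha|t|,\beta|t|)\ \text{ for }t\le0 .$$
Then $0\le r<1$, $\Pi=(1-r)(1+w)$, and $0.873r\le w\le1.145r$. Define
$$k=b(1-r)\big(1+\tfrac67r\big)\le b\Pi,\qquad \tilde K_j=K_j+k\xi_j,\qquad \psi_j=\frac1{1+\frac23\xi_j}.$$

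### 3.1 A one-dimensional estimate

We omit the index on $\xi_j$, and let
$$Q_j=-\kappa_j\partial_\xi\tilde K_j+\tilde K_j\Big(\frac{3\xi\mp\delta}2+s_j\frac{1-K_j}\xi\Big).$$

**Lemma 3.1.** *With $\Lambda=1.65+0.2r+1.2r^2$, we have $\psi_j\big(\xi+Q_j/\tilde K_j+\frac23\kappa_j\psi_j\big)\le\Lambda$.*

*Proof.* The claim is $Q_j\le P_j(\Lambda)\tilde K_j$, where
$$P_j(\Lambda)=\Lambda\big(1+\tfrac23\xi\big)-\frac32\mp d+\frac{5/2\pm3d}{3+2\xi}.$$
Since $1/(3+2\xi)\ge(5-2\xi)/16$,
$$P_1(1.65)\ge0.922+0.736\xi,\qquad P_2(1.65)\ge0.936+0.816\xi .$$
We have $k=(1-\vartheta)b$ and $\Lambda=1.65+1.4\vartheta$, with $\vartheta=(r+6r^2)/7$. Both $Q_j$ and $\tilde K_j$ are affine in $k$, and $K_j\le\tilde K_j$. It therefore suffices to treat $(k,\Lambda)=(b,1.65)$ and $(0,3.05)$. By (2.7),
$$Q_j=\Big(\frac B2-k\Big)\kappa_j-\frac d4+\frac k2\xi(3\xi\mp\delta)\pm\frac14\Big((1+k^2)\xi-\frac{(1-\tilde K_j)^2}\xi\Big).$$

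*The case $k=b$.* Since $B\le5b$,
$$Q_j\le0.8242\pm\omega\xi\mp\frac{(1-\tilde K_j)^2}{4\xi},\qquad \omega=\frac{1+b^2}4-\frac b2(2\beta-\alpha)\in[0.0807,0.105].$$
By (2.8), $\tilde K_j\ge(1+(b\pm d)\xi)/(1+\xi/b)$.

For $j=1$ it suffices to note that
$$(0.922+0.736\xi)(1+0.64\xi)-(0.825+0.105\xi)(1+\xi/b)\ge0.097-0.246\xi+0.284\xi^2>0 .$$

For $j=2$, the two bounds in (2.8) give $|1-\tilde K_2|\le1.351\,\xi/(1+\xi/b)$. The inequality $27z\le4(1+z)^3$, with $z=\xi/b$, then yields $Q_2\le0.863-0.013\xi$. Finally,
$$(0.936+0.816\xi)(1+0.427\xi)-(0.863-0.013\xi)(1+\xi/b)\ge0.073-0.306\xi+0.371\xi^2>0 .$$

*The case $k=0$.* Write $K_j=\kappa_j/(1+f\xi)$, where $0\le f\le16/9$ by (2.8). Then
$$\frac{Q_j}{K_j}=\frac B2(1+f\xi)+\frac{-d\pm\xi(1-f^2)}{4(1+f\xi)} .$$
This is at most $1.407+2.5\xi$ for $j=1$, and at most $1.6+2.5\xi$ for $j=2$. On the other hand,
$$P_1(3.05)\ge2.322+1.669\xi,\qquad P_2(3.05)\ge2.336+1.749\xi .$$
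The claim follows because $\ell_1\le1.07$ and $\ell_2\le0.962$. ∎

### 3.2 The correcting field

Put
$$\rho=2.2-0.3r,\qquad \tau=\frac\rho{1+w},\qquad \eta=0.67-0.44r,\qquad \varphi=\frac{2(1-e^{-bt/2})}t .$$
Then $0<\varphi\le b$ for $t\ge0$, and $0<\varphi\le b(1+0.15r)$ for $t\le0$. In the coordinates $(R,\xi_1,\xi_2,t)$, define
$$Z=\frac t2(\eta-\Pi\tau)R\partial_R+t^2\Pi\tau\,\partial_t-t\varphi\,\psi_1\psi_2\sum_j\theta_j\kappa_j\partial_j,\qquad \Theta=\frac{W^2\tilde K_1\tilde K_2}{R^4\sigma^2a_1a_2}.$$
Let $(Y,Y^\varepsilon)$ be the $X$- and $\varepsilon$-components of the field $\Theta Z$ on $\Omega\times\mathbb R$. This field vanishes on $\{\varepsilon=0\}$ and is smooth up to that hyperplane from each side.

**Proposition 3.2.** *We have $\varepsilon\,(\operatorname{div}_XY+\partial_\varepsilon Y^\varepsilon)\le0$ and $|Y|^2\le4\dot W^2Y^\varepsilon$.*

*Proof.* **Step 1: the divergence.** By (2.4), the measure $\Theta\,dX\,d\varepsilon$ has density proportional to
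$$R^6Me^{bt/2}\,\mathcal G_1\mathcal G_2/\sigma,\qquad \mathcal G_j=\xi_j^{s_j}E_j^2\mu_j\tilde K_j .$$
The last term of $Z$ therefore contributes $t\varphi\Gamma$ to $\operatorname{div}(\Theta Z)/\Theta$, where
$$\Gamma=-\frac\sigma{\mathcal G_1\mathcal G_2}\sum_j\partial_j\Big(\mathcal G_1\mathcal G_2\psi_1\psi_2\frac{\xi_j\kappa_j}{\sigma^2}\Big)=\psi_1\psi_2\sum_j\theta_j\Big(\sigma+\frac{Q_j}{\tilde K_j}+\frac23\kappa_j\psi_j\Big).$$
Here we used $\sum_j\partial_j(\xi_j\kappa_j/\sigma^2)=-1$ and $\sum_j\theta_js_j/\xi_j=0$. Lemma 3.1 and the inequality $\psi_i(\Lambda+\xi_i)\le\Lambda$ give $\Gamma\le\Lambda$.

The term containing $\partial_t\tilde K_j$ has the sign of $-t$, so we may discard it. Using $(M\Pi)'/M=(3\alpha-4\beta-7t)/2$, we find
$$\begin{aligned}\frac{2\operatorname{div}(\Theta Z)}{t\,\Theta}&\le7\eta+2\varphi\Lambda+2\Pi(2\tau+t\tau')-(7+Dt-bt\Pi)\tau\\&=7\eta+2\varphi\Lambda-g\rho-0.6\,r(1-r),\end{aligned}\tag{3.1}$$
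where
$$g=\begin{cases}3-\dfrac{2w(1-r)}{1+w}+b|t|(1-r),&t<0,\\[2mm] 3+\dfrac{(r-w)(1-r)+r(r+w)}{1+w}-bt(1-r),&t>0.\end{cases}$$

For $t<0$ we have $w\le0.925r$, so $2w/(1+w)\le r(1.85-0.888r)$. Also $b|t|\ge0.525r$. For $t>0$ we have $g\ge3-0.747r(1-r)+r^2$. In both cases
$$g\ge3-r(1-r)(1.325-0.888r).$$
Hence the negative of the right side of (3.1) is at least
$$0.053+r\big(-0.639+3.282r-2.82r^2+0.266r^3\big).$$
For $r\le\frac14$ this exceeds $0.053-0.639r+2.577r^2>0$. On $[\frac14,1]$ the cubic in parentheses is concave and positive at both ends. This proves the first assertion.

**Step 2: the size.** By (2.9) and the arithmetic–geometric mean inequality, $\Theta\le4\dot W^2$. So it suffices to prove $|Z^X|^2\le Z^\varepsilon$.

We have $Z^\varepsilon=t^2R^2\eta$ and
$$Z^X=\frac{t\eta}2X-\frac{t\Pi\tau}2\mathsf D-t\varphi\psi_1\psi_2\sum_j\theta_j\kappa_j\partial_j .$$
By (2.3), $X\cdot\mathsf D=R^2$ and $X\cdot\partial_j=\mp\varepsilon/2$. Together with (2.2), this reduces our claim to $\mathrm I+\mathrm{II}\le4\eta$, where
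$$\mathrm I=\Pi\tau^2a_1a_2-2\Pi\tau\eta+\eta^2\big(1+t(d-\xi_1+\xi_2)\big),$$
$$\mathrm{II}=\sum_j\theta_j\kappa_j\big(a_j\varphi^2\psi_1^2\psi_2^2\pm2t\eta\varphi\psi_1\psi_2\big).$$

Let $j$ be the index with $a_j\ge1$, and $i$ the other index. Put $u=\xi_j/\ell_j$ and $u'=\xi_i/\ell_i$, so that $a_j=1+wu$ and $a_i=1-ru'$.

With $\lambda=w(1-u)+ru'$, we have $a_1a_2\le1+w-\lambda$, and the coefficient of $\eta^2$ in $\mathrm I$ equals $1-r+\lambda$. Thus
$$\mathrm I\le(1-r)(\rho-\eta)^2-\lambda\,\mathcal D,\qquad \mathcal D=\frac{(1-r)\rho^2}{1+w}-\eta^2 .\tag{3.2}$$

In $\mathrm{II}$, the cross term of index $i$ is nonpositive. We also have $\kappa_i\psi_i\le1$, $\kappa_j\psi_j\le1-u/2$ and $\psi_j^2\le1-u/2$. The factor $a_j\psi_j$ is at most $1+0.26r$ for $t>0$, and at most $1+0.18r$ for $t<0$. These bounds give
$$\mathrm{II}\le\Big(1-\frac u2\Big)\mathcal F,\qquad \mathcal F=0.317+0.18r+1.25r\eta=0.317+1.0175r-0.55r^2 .$$

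Suppose first that $\mathcal D\ge0$. Then we may replace $\lambda$ by $w(1-u)$ in (3.2). The resulting bound for $\mathrm I+\mathrm{II}$ is affine in $u$, so only $u=0$ and $u=1$ need checking. We compute
$$\mathcal S:=4\eta-(1-r)(\rho-\eta)^2-\mathcal F\ge0.022-0.865r+0.958r^2 .$$
The case $u=1$ is
$$\mathcal S+\tfrac12\mathcal F\ge0.18-0.357r+0.683r^2>0 .$$
For $u=0$, use $w/(1+w)\ge0.466r$, $\rho^2\ge3.61$ and $\eta^2\le0.4489-0.396r$. These give $w\mathcal D\ge1.168r-1.229r^2$, and so
$$\mathcal S+w\mathcal D\ge0.022+0.303r-0.271r^2>0 .$$

Suppose now that $\mathcal D<0$. Then (3.2) and $\lambda\le w+r$ give
$$\mathrm I\le\frac{(1-r)^2\rho^2}{1+w}-2(1-r)\rho\eta+(1+w)\eta^2\le(1+w)\eta^2 .$$
Finally,
$$4\eta-(1+1.145r)\eta^2-\mathcal F\ge1.914-2.702r+1.031r^2-0.222r^3 .$$
The right side decreases on $[0,1]$ and equals $0.021$ at $r=1$. ∎

### 3.3 Proof of the theorem

Let $v=U$ outside a ball $\mathcal B$, which we may take centered at the origin. We divide the proof into three steps.

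**Step 1: truncation.** For $\varepsilon=\pm m$ we have $R^2\ge\beta m$. Since $1+dt\ge\beta^2$, formula (2.3) shows that $\sigma$ is bounded below on $\mathcal B$ when $m$ is large. By Proposition 2.4, $\nabla W_{\pm m}\to0$ uniformly on $\mathcal B\cap\Omega$, and $W_{-m}(\cdot,0)=0$ in $\mathcal B$ for large $m$.

The function $\max(W_{-m},\min(v,W_m))$ equals $U$ outside $\mathcal B$, and its energy is at most $J(v,\mathcal B)+o(1)$. We may therefore assume $W_{-m}\le v\le W_m$. By (2.9),
$$v(X)=W_{\varepsilon_v(X)}(X)$$
for a bounded function $\varepsilon_v\in H^1_{\rm loc}(\Omega)$ that vanishes outside $\mathcal B$.

**Step 2: the calibration inequality.** Define
$$\Psi(X)=\int_0^{\varepsilon_v(X)}\big(2\dot W\nabla W+Y\big)(X,\varepsilon)\,d\varepsilon .$$
By the chain rule,
$$\begin{aligned}\operatorname{div}\Psi={}&(2\dot W\nabla W+Y)\cdot\nabla\varepsilon_v+|\nabla W|^2-|\nabla U|^2-Y^\varepsilon\\&+\int_0^{\varepsilon_v}\big(2\dot W\Delta W+\operatorname{div}_XY+\partial_\varepsilon Y^\varepsilon\big)\,d\varepsilon ,\end{aligned}$$
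where the first line is evaluated at $\varepsilon=\varepsilon_v(X)$.

The integral is nonpositive by Propositions 2.4 and 3.2. Proposition 3.2 also gives $Y\cdot\nabla\varepsilon_v-Y^\varepsilon\le\dot W^2|\nabla\varepsilon_v|^2$. Since $\nabla v=\nabla W+\dot W\nabla\varepsilon_v$, we obtain
$$\operatorname{div}\Psi\le|\nabla v|^2-|\nabla U|^2\quad\text{in }\Omega .$$

For each $h>0$, the field $\Psi$ is bounded on $\{y\ge h\}$. The sets $\{x'=0\}$ and $\{x''=0\}$ have codimension at least three, so they can be removed by cutoffs. Let $\chi_h(y)$ rise linearly from $0$ at $y=h$ to $1$ at $y=2h$. Testing with $\chi_h$ gives
$$-\frac1h\int_h^{2h}\!\!\int\Psi^y\,dx\,dy\le\int\chi_h\big(|\nabla v|^2-|\nabla U|^2\big).\tag{3.3}$$

**Step 3: the flux through $\{y=0\}$.** Below, $O(\sigma)$ is uniform over the whole coordinate range. From $y=R\sqrt{\xi_1\xi_2}$, (2.2) and (2.9),
$$W^2=y\,e^{bt/2}\sqrt{\theta_1/\theta_2}\;E_1^2E_2^2,\qquad \partial_yW=\frac{\theta_2W}y(1+O(\sigma)),$$
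$$\dot W=\frac{W(1+O(\sigma))}{2\sigma R^2},\qquad Z^y=-\frac y\sigma\big(t\varphi+O(\sigma)\big).$$
So the integrand of $\Psi^y$ is
$$\mathfrak f=\frac{e^{bt/2}\sqrt{\theta_1\theta_2}}{\sigma R^2}\big(1-t\varphi\,\theta_1+O(\sigma)\big).$$
By (2.5),
$$\partial_\varepsilon\theta_1=\frac{\theta_1\theta_2}{\sigma R^2}\Big(\frac{\kappa_1}{a_1}+\frac{\kappa_2}{a_2}\Big)>0 .$$
If $\xi_j\le\ell_j/2$ for some $j$, the last factor is bounded below, and
$$\mathfrak f\,d\varepsilon=e^{bt/2}\big(1-t\varphi\,\theta_1+O(\sigma)\big)\frac{d\theta_1}{2\sqrt{\theta_1\theta_2}} .\tag{3.4}$$
Otherwise $y\le R\le2y$, so $|\mathfrak f|\le Cy^{-2}$ and $|\varepsilon|\le Cy^2$. Hence $\Psi^y$ is uniformly bounded.

Fix $x$ with $x',x''\ne0$ such that $v(x,\cdot)$ and $U(x,\cdot)$ are of class $H^1$ near $y=0$. Almost every $x$ has this property. Then
$$v(x,y)=v(x,0)+o(\sqrt y)\quad\text{as }y\to0 .$$
By the formula for $W^2$, the value of $\theta_1$ at $\varepsilon=\varepsilon_v(x,y)$ tends to $1$ if $v(x,0)>0$, and to $0$ if $v(x,0)=0$. The same holds for $U$ at $\varepsilon=0$.

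For $|\varepsilon|\le m$, $R$ stays between two positive constants depending on $x$. Thus $\xi_1\xi_2\to0$, and (3.4) applies for small $y$. For each fixed $\theta_1\in(0,1)$ we have $\sigma\to0$. By (2.1), $t$ then tends to a limit that depends only on $x$. The definition of $\varphi$ gives
$$e^{bt/2}\int_0^1\frac{1-t\varphi\,\theta}{2\sqrt{\theta(1-\theta)}}\,d\theta=\frac\pi2\,e^{bt/2}\Big(1-\frac{t\varphi}2\Big)=\frac\pi2 .$$
Dominated convergence in (3.4) therefore yields
$$\lim_{y\to0}\Psi^y(x,y)=\frac\pi2\big(\mathbf 1_{\{v(x,0)>0\}}-\mathbf 1_{\{U(x,0)>0\}}\big).$$

Letting $h\to0$ in (3.3) gives $J(U,\mathcal B)\le J(v,\mathcal B)$. By Proposition 2.4, the positivity set of $U$ is $\{|x'|<\alpha|x''|\}$. This completes the proof of Theorem 1.2. ∎
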